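\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spec}{spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{case}{Case}
\numberwithin{equation}{section}

\begin{document}
\title[Cohomological equation of unipotent flows]
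{Optimal regularity and tameness for the cohomological equation of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Key words and phrases:} Unipotent flow, cohomological equation, tame estimate, unitary representation, extremal element}

\begin{abstract}
Let $U$ be a nonzero nilpotent element of the Lie algebra $\fg$ of a simple linear Lie group $G$. We study the equation $Uf=g$ in unitary representations with a spectral gap. For root vectors of $\mathfrak{sl}(n,\RR)$, $n\geq3$, Z.~J.~Wang proved that $\norm{f}_s\leq C\norm{g}_{s+7}$. We prove that $\norm{f}_s\leq C\norm{g}_{s+1}$ when $2s\notin\ZZ$. A smaller loss is never possible, and on $SL(n,\RR)/\Gamma$ this estimate fails whenever $2s\in\ZZ$.

The same estimate holds for any $G$ if $[U,[U,\fg]]=\RR U$. For every other nilpotent element and every lattice $\Gamma$ we show that the equation on $G/\Gamma$ is not tame. We also bound the solution for arbitrary $U$. For matrices of rank two, the number of derivatives in this bound is optimal on $SL(n,\RR)/SL(n,\ZZ)$ up to an additive constant.
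\end{abstract}

\maketitle

\section{Introduction}
\subsection{Various unipotent flows} Let $G$ be a connected non-compact simple Lie group of matrices with Lie algebra $\fg$, let $\Gamma$ be a lattice in $G$, and let $U\in\fg$ be nilpotent and nonzero. Left translation by $\exp(tU)$ is a unipotent flow on $G/\Gamma$. Its cohomological equation
\begin{align}\label{eq:coh}
Uf=g
\end{align}
makes sense in every unitary representation of $G$. Writing $\fu_{i,j}$ for the elementary matrices, we have three basic examples:
\begin{itemize}
\item the horocycle flow, where $G=SL(2,\RR)$;
\medskip
\item the root flows, where $G=SL(n,\RR)$, $n\geq 3$, and $U=\fu_{i,j}$, $i\neq j$;
\medskip
\item the flows generated by sums of root vectors, such as $\fu_{1,2}+\fu_{2,3}$ and $\fu_{1,2}+\fu_{3,4}$.
\end{itemize}
One wants to know how many derivatives of $g$ are needed to control $s$ derivatives of $f$. The equation is called tame if $s+r$ derivatives suffice for a fixed $r$. Estimates of this kind are the input of KAM schemes for parabolic actions (see \cite{W19}).

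For the horocycle flow, Flaminio and Forni \cite{FF} showed that invariant distributions are the only obstructions to solving \eqref{eq:coh}, and obtained a loss of $1+\epsilon$ derivatives. Mieczkowski \cite{Mi} and Ram\'irez \cite{Ra} carried their approach over to cocycles of higher rank unipotent actions. In \cite{Ra} smoothness comes from the subelliptic theorem of Katok and Spatzier \cite{KS}, at the cost of a fixed proportion of the derivatives.

Tame estimates for the root flows are due to Wang \cite[Theorem 2.1]{W12}, who obtained a loss of $7$ derivatives by applying Mackey theory to subgroups $SL(2,\RR)\ltimes\RR^2$. She extended the method to further split groups in \cite{W15}; twisted and fractional equations are treated in \cite{W18,W26}. Unipotent \emph{maps} behave differently. Tanis and Wang \cite{TW1,TW2} proved that the horocycle map requires between $2s+\frac12$ and $2s+1+\epsilon$ derivatives, although the solution is tame along a hyperplane of $\mathfrak{sl}(2,\RR)$, and they obtained analogous results for root maps. As far as we know, neither the optimal loss for root flows nor the class of tame unipotent flows has been determined before.

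In this paper we answer both questions. The upper bounds rest on three observations. Let $(X,U,V)$ be an $\mathfrak{sl}_2$-triple. First, the Casimir operator gives an exact formula for the norm of $\abs{V}^{s+1}Uf$ in terms of $\abs{V}^sf$. This amounts to taking a Mellin transform, a tool used for the twisted equation in \cite{W18}. Second, the resulting estimate holds for every $V$ that completes $U$ to a triple, and for a root vector of $\mathfrak{sl}(n,\RR)$ such vectors $V$ span the whole Lie algebra. This step is related to the ``centralizer trick'' of \cite{W12}, attributed there to Flaminio, which differentiates the equation along the centralizer of $U$; here the centralizer is used to move the triple. Third, for general $U$, a commutator identity in the enveloping algebra controls all derivatives of weight at least two. The lower bounds come from rescaling by $\exp(tX)$ and from rapidly oscillating first integrals of the flow.

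\section{Background, definitions, and statement of results}
\subsection{Preliminaries on nilpotent elements and coboundaries} Throughout, $G$ and $U$ are as above, and $(\pi,\HH)$ is a nonzero unitary representation of $G$ with a \emph{spectral gap}, that is, without almost invariant vectors. The space $L^2_0(G/\Gamma)$ of functions with zero average is an example for every lattice $\Gamma$ \cite{Be}. If $G$ has property $(T)$, so is every representation without nonzero invariant vectors.

By the Jacobson--Morozov theorem there are $X,V\in\fg$ with
\begin{align*}
[X,U]=2U,\qquad [X,V]=-2V,\qquad [U,V]=X.
\end{align*}
Let $\fs$ be the span of this triple and $S$ the corresponding connected subgroup. It is closed and isomorphic to $SL(2,\RR)$ or $PSL(2,\RR)$. We normalize its Casimir operator as
\begin{align}\label{eq:cas}
\Omega=X^2+2UV+2VU+1=(X+1)^2+4VU,
\end{align}
and write $\spec\Omega$ for its spectrum in $\HH$.

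Eigenvalues of $\ad X$ are called \emph{weights}, and $\fg=\bigoplus_{\abs{j}\leq m}\fg_j$ is the weight decomposition. The largest weight $m\geq2$ is the \emph{height} of $U$. If $U\in\mathfrak{sl}(n,\RR)$ has largest Jordan block of size $d$, then $m=2d-2$. Put
\begin{align*}
\ft=\RR V\oplus\fg_{\geq-1}.
\end{align*}
The element $U$ is \emph{extremal} if $[U,[U,\fg]]=\RR U$. Decomposing $\fg$ under $\fs$ shows that this is equivalent to $\ft=\fg$. In $\mathfrak{sl}(n,\RR)$ the extremal elements are the nilpotent matrices of rank one. In a split algebra the long root vectors are extremal, and the short ones, if any, are not. A complex algebra regarded as a real one has no extremal elements.

Let $\HH^s$ be the Sobolev space of order $s\geq 0$, with norm $\norm{\cdot}_s$ and dual $\HH^{-s}$ (see Section \ref{sec:sob}). A distribution is $U$-invariant if it vanishes on $U\HH^\infty$. In \eqref{eq:coh}, $U$ denotes the skew-adjoint generator of $\pi(\exp tU)$.

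\begin{definition}
A pair $(s,\sigma)$ of nonnegative numbers is \emph{admissible} if \eqref{eq:coh} has a solution $f\in\HH^s$ for every $g\in\HH^\sigma$ annihilated by the $U$-invariant distributions in $\HH^{-\sigma}$. The equation is \emph{tame} if there is $r$ such that $(s,s+r)$ is admissible for all $s\geq0$.
\end{definition}

For an admissible pair the solution is unique and satisfies $\norm{f}_s\leq C\norm{g}_\sigma$ (Lemma \ref{le:apriori}). Positive constants $C$ and $c$ may depend on the representation, on the orders of the norms and on the chosen elements of $\fg$, but not on $f$ or $g$.

\subsection{Statement of the results} The first theorem lists all admissible pairs for an extremal element.

\begin{theorem}\label{th:main}
Suppose $U$ is extremal. Then $(s,\sigma)$ is admissible if and only if
\begin{enumerate}
\item $\sigma>s+1$, or
\item $\sigma=s+1$ and $(2s+1)^2\notin\spec\Omega$.
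\end{enumerate}
In particular, $(s,s+1)$ is admissible whenever $2s\notin\ZZ$.
\end{theorem}

The theorem includes the horocycle flow, where it decides the endpoint of the estimate of \cite{FF}. For root flows it gives the optimal form of the estimate in \cite[Theorem 2.1]{W12}.

\begin{corollary}\label{cor:sl}
Let $G=SL(n,\RR)$, $n\geq3$, let $i\neq j$, and suppose that $\pi$ has no nonzero invariant vectors.
\begin{enumerate}
\item If $g\in\HH^\infty$ and $f\in\HH$ solves $\fu_{i,j}f=g$, then
\begin{align*}
\norm{f}_s&\leq C_s\norm{g}_{s+1} &&\text{for } s>0,\ 2s\notin\ZZ,\\
\norm{f}_s&\leq C_{s,\epsilon}\norm{g}_{s+1+\epsilon} &&\text{for } s\geq0,\ \epsilon>0,
\end{align*}
with constants independent of $\pi$.
\item There is no $\pi$ and no $s$ for which such an estimate holds with a loss smaller than $1$.
\item If $\HH=L^2_0(G/\Gamma)$ for a lattice $\Gamma$, the first estimate in (1) fails for every $s\geq0$ with $2s\in\ZZ$.
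\end{enumerate}
\end{corollary}

The bounds in (1) apply in particular to the common solutions of the cocycle equations in \cite[Theorem 2.3]{W12}, and replace the loss $7$ there as well.

The next theorem shows that extremality is also necessary for tameness.

\begin{theorem}\label{th:nontame}
Let $\HH=L^2_0(G/\Gamma)$, where $\Gamma$ is any lattice in $G$. Then \eqref{eq:coh} is tame if and only if $U$ is extremal. More precisely, for integers $k\geq1$:
\begin{enumerate}
\item for each $Z\in\fg\setminus\ft$ there is $\gamma>1$, independent of $k$, such that an estimate $\norm{Z^kf}\leq C\norm{Uf}_\sigma$ on $\HH^\infty$ forces $\sigma\geq\gamma k-\frac14$;
\item if $U$ is not extremal and $(k,\sigma)$ is admissible, then $\sigma\geq\frac75k-\frac14$, and $\sigma\geq\frac32k-\frac14$ when $m$ is even.
\end{enumerate}
\end{theorem}

Thus on $SL(n,\RR)/\Gamma$ the tame unipotent flows are exactly those whose generator has rank one. For the remaining flows we have the following upper bounds.

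\begin{theorem}\label{th:general}
Let $U$ have height $m$, put $\kappa=1+\lceil m/2\rceil$, and let $k\geq1$ be an integer.
\begin{enumerate}
\item For $Z_1,\dots,Z_k\in\RR V\oplus\fg_{\geq0}$ and $f\in\HH^\infty$,
\begin{align*}
\norm{Z_1\cdots Z_kf}\leq C\norm{Uf}_{k+\kappa+2}.
\end{align*}
If $\fg_3=0$, this holds for all $Z_1,\dots,Z_k\in\ft$.
\item The pair $(k,\kappa k+\kappa+2)$ is admissible. In particular, if $g\in\HH^\infty$ is annihilated by all $U$-invariant distributions, then \eqref{eq:coh} has a solution in $\HH^\infty$.
\end{enumerate}
\end{theorem}

When $\fg_3=0$, for example when all weights are even, the last two theorems identify $\ft$ as the exact set of tame directions on $G/\Gamma$. On compact quotients the qualitative assertion in (2) can also be reached by the methods of \cite{Ra,W12}; the new point is the rate $\kappa$. In $\mathfrak{sl}(n,\RR)$ this rate is the size of the largest Jordan block, and it cannot be improved in general.

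\begin{theorem}\label{th:ranktwo}
Let $U\in\mathfrak{sl}(n,\RR)$ be nilpotent of rank two, with largest Jordan block of size $d\in\{2,3\}$. Let $\HH$ be $L^2(\RR^n)$ or $L^2_0(SL(n,\RR)/SL(n,\ZZ))$. Then for every integer $k\geq1$,
\begin{align*}
dk+\tfrac12\leq\inf\{\sigma:(k,\sigma)\text{ is admissible}\}\leq dk+d+2.
\end{align*}
\end{theorem}

This covers all unipotent flows on $SL(3,\RR)/SL(3,\ZZ)$: the infimum is $k+1$ for a generator of rank one and $3k+O(1)$ otherwise.

\begin{remark}
We do not determine the optimal rate for every non-tame flow. For matrices of rank at least three, our results only place the rate on $SL(n,\RR)/\Gamma$ between $\frac32$ and $d$. We also do not decide whether all of $\ft$ is tame when $\fg_3\neq0$.
\end{remark}

Section \ref{sec:prelim} collects the facts that we quote, and Section \ref{sec:sl2} contains the estimate along $V$. Theorem \ref{th:main} and Corollary \ref{cor:sl} are proved in Section \ref{sec:main}. Theorems \ref{th:nontame}, \ref{th:general} and \ref{th:ranktwo} are proved in Sections \ref{sec:nontame}, \ref{sec:general} and \ref{sec:ranktwo}.

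\section{Preliminaries on unitary representation theory}\label{sec:prelim}
\subsection{Sobolev spaces and regularity theorems}\label{sec:sob} Fix a basis $\{Y_j\}$ of $\fg$. The space $\HH^s$ is the domain of $(1-\sum Y_j^2)^{s/2}$. For an integer $s$ its norm is equivalent to the sum of the norms of all derivatives of order at most $s$ (see \cite{Go}). For $Z\in\fg$ we define $\abs{Z}$ by the spectral theorem and set
\begin{align*}
\norm{f}_{Z,s}=\norm{(1+\abs{Z})^sf}.
\end{align*}
Both families of norms come from powers of a positive self-adjoint operator, so both are complex interpolation scales.

We use three standard results, valid in any unitary representation of a Lie group.

\begin{theorem}[Poulsen \cite{Po}]\label{th:poulsen}
A dense invariant subspace consisting of smooth vectors is dense in the Fr\'echet space of all smooth vectors.
\end{theorem}

\begin{theorem}[{\cite{NS}, \cite[Chapter I.6]{Ro}}]\label{th:elliptic}
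If $Z_1,\dots,Z_N$ is a basis of $\fg$ and $k\geq1$, then $(-1)^k\sum Z_i^{2k}$ is self-adjoint on $\HH^{2k}$, and its graph norm is equivalent to $\norm{\cdot}_{2k}$.
\end{theorem}

\begin{theorem}[{ter Elst and Robinson \cite{ER1}, \cite[\S9]{ER2}}]\label{th:sub}
Let $Z_1,\dots,Z_p\in\fg$ and $k\geq1$. For every word $D$ of length at most $k$ in $Z_1,\dots,Z_p$,
\begin{align*}
\norm{Df}\leq C\Bigl(\norm{f}+\sum_{i=1}^p\norm{Z_i^kf}\Bigr),\qquad f\in\HH^\infty.
\end{align*}
\end{theorem}

Theorem \ref{th:sub} is the G\aa rding inequality for the subcoercive operator $(-1)^k\sum Z_i^{2k}$ on the analytic subgroup generated by the $Z_i$. It is needed only in Section \ref{sec:general}. Elsewhere we use the following known fractional form of Theorem \ref{th:elliptic} (compare \cite{Go}), whose proof is short.

\begin{lemma}\label{le:basis}
For any basis $Z_1,\dots,Z_N$ of $\fg$ and any real $s\geq0$, the norms $\norm{f}_s$ and $\sum_i\norm{f}_{Z_i,s}$ are equivalent on $\HH^\infty$.
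\end{lemma}
\begin{proof}
Choose an integer $k$ with $2k>s$. Interpolation between the orders $0$ and $2k$ gives $\norm{f}_{Z_i,s}\leq C\norm{f}_s$.

For the converse, put $A_i=1+(-1)^kZ_i^{2k}$ and $L=\sum A_i\geq1$. By Theorem \ref{th:elliptic}, $L^{-1}:\HH\to\HH^{2k}$ is bounded. Hence $\norm{L^{-1}A_if}_{2k}\leq C\norm{f}_{Z_i,2k}$. Moreover $A_iL^{-1}$ is bounded on $\HH$, and taking adjoints gives $\norm{L^{-1}A_if}\leq C\norm{f}$. By interpolation, $\norm{L^{-1}A_if}_s\leq C\norm{f}_{Z_i,s}$. Since $f=\sum_iL^{-1}A_if$, the lemma follows.
\end{proof}

\subsection{Restriction to $S$} Let $\HH_S^\infty$ be the space of $S$-smooth vectors. The operator $\Omega$ is essentially self-adjoint on $\HH_S^\infty$, and its spectral projections commute with $\pi(S)$ \cite{NS}. The unitary dual of $SL(2,\RR)$ (see \cite{HT}) gives
\begin{align}\label{eq:spec}
\spec\Omega\subset(-\infty,1]\cup\{\nu^2:\nu=2,3,\dots\}.
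\end{align}
For an integer $\nu\geq1$, $\Omega$ equals $\nu^2$ on the discrete series representation of lowest $SO(2)$-type $\nu+1$. By the Howe--Moore theorem \cite{HM}, the operators $U$ and $V$ are injective.

Since $\pi$ has a spectral gap, some tensor power of $\pi$ is weakly contained in the regular representation of $G$ (see \cite{Co,Sh}). The subgroup $S$ is closed and not amenable, so $\pi|_S$ has no almost invariant vectors. The elements of a compact subset of $S$ are products of a bounded number of factors $\exp(tU)$ and $\exp(tV)$ with $\abs{t}\leq1$. Using $\abs{e^{ix}-1}\leq2\abs{x}^s$ for $0<s\leq1$, we obtain
\begin{align}\label{eq:gap}
\norm{f}\leq C\bigl(\norm{Uf}+\norm{\abs{V}^sf}\bigr),\qquad f\in\HH^\infty.
\end{align}
The inequality extends to $s>1$, because then $\norm{Vf}\leq\epsilon\norm{f}+C_\epsilon\norm{\abs{V}^sf}$.

Put $a_t=\exp(tX)$. For $Y\in\fg_j$ and $s\geq0$ we have
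\begin{align}\label{eq:scale}
Y\pi(a_t)=e^{-jt}\pi(a_t)Y,\qquad \abs{Y}^s\pi(a_t)=e^{-jst}\pi(a_t)\abs{Y}^s.
\end{align}

\subsection{Reduction to a priori estimates}
\begin{lemma}\label{le:apriori}
The pair $(s,\sigma)$ is admissible if and only if
\begin{align}\label{eq:apriori}
\norm{f}_s\leq C\norm{Uf}_\sigma\qquad\text{for all }f\in\HH^\infty.
\end{align}
In this case the solutions in the definition of admissibility satisfy the same estimate.
\end{lemma}
\begin{proof}
By the Hahn--Banach theorem, the common kernel of the invariant distributions in $\HH^{-\sigma}$ is the closure $\mathcal B$ of $U\HH^\infty$ in $\HH^\sigma$. Suppose \eqref{eq:apriori} holds and $Uf_j\to g$ in $\HH^\sigma$, with $f_j\in\HH^\infty$. Then $f_j$ converges in $\HH^s$ to some $f$ with $\norm{f}_s\leq C\norm{g}_\sigma$, and $Uf=g$ because $U$ is closed.

Conversely, suppose the pair is admissible. Since $U$ is closed and injective, $U^{-1}:\mathcal B\to\HH^s$ is well defined and has closed graph. It is therefore bounded.
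\end{proof}

\section{Coboundary for the horocycle flow of $S$}\label{sec:sl2}
In this section $U$ is any nonzero nilpotent element. The estimates below involve only derivatives along $V$.

\begin{proposition}\label{po:V}
Let $s\geq0$. An inequality
\begin{align}\label{eq:hom}
\norm{\abs{V}^sf}\leq C\norm{\abs{V}^{s+1}Uf},\qquad f\in\HH^\infty,
\end{align}
holds if and only if $(2s+1)^2\notin\spec\Omega$. This is the case whenever $2s\notin\ZZ$.
\end{proposition}
\begin{proof}
The last assertion follows from \eqref{eq:spec}. Put $\alpha=2s+1$. The operators $X$ and $\Omega$ commute strongly, so their joint spectral calculus defines a normal operator
\begin{align*}
T=\Omega-(X+\alpha)^2.
\end{align*}
Let $f\in\HH_S^\infty$. By \eqref{eq:scale}, $\pi(a_t)\abs{V}^sf=e^{-2st}\abs{V}^s\pi(a_t)f$. The right side is smooth in $t$, since $\abs{V}^s:\HH_S^\infty\to\HH$ is continuous. Differentiating, and using that $\Omega$ commutes strongly with $V$, we get
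\begin{align}\label{eq:intertwine}
X^j\Omega^l\abs{V}^sf=\abs{V}^s(X-2s)^j\Omega^lf,\qquad j,l\geq0.
\end{align}
By \eqref{eq:cas} it follows that $T\abs{V}^sf=4\abs{V}^sVUf$. Hence
\begin{align}\label{eq:identity}
\norm{T\abs{V}^sf}=4\norm{\abs{V}^{s+1}Uf},\qquad f\in\HH_S^\infty.
\end{align}

Suppose $\alpha^2\notin\spec\Omega$. Write a point of $\spec\Omega$ as $\nu^2$, with $\nu$ real or purely imaginary. For $\tau\in\RR$, the number
\begin{align*}
\abs{\nu^2-(i\tau+\alpha)^2}=\abs{\alpha-\nu+i\tau}\,\abs{\alpha+\nu+i\tau}
\end{align*}
is at least $\abs{\alpha^2-\nu^2}$ if $\nu$ is real, and at least $\alpha^2$ if $\nu$ is imaginary. Thus $T$ is bounded below, and \eqref{eq:identity} gives \eqref{eq:hom}.

Conversely, suppose \eqref{eq:hom} holds. By Theorem \ref{th:poulsen} for $S$, it extends to $\HH_S^\infty$. Then \eqref{eq:identity} shows that $T$ is bounded below on $\mathcal C=\abs{V}^s\HH_S^\infty$.

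We claim that $\mathcal C$ is a core for $T$. By Theorem \ref{th:poulsen} for $\exp(\RR V)$, the space $\HH_S^\infty$ is a core for the injective self-adjoint operator $\abs{V}^s$. So $\mathcal C$ is dense in $\HH$. It is invariant under the representation $(t,r)\mapsto\pi(a_t)e^{ir\Omega}$ of $\RR^2$, and by \eqref{eq:intertwine} it consists of smooth vectors for this representation. Theorem \ref{th:poulsen} now proves the claim. Therefore $0\notin\spec T$.

Finally, the unitary operators $\abs{V}^{i\tau}$ commute with $\Omega$ and conjugate $X$ to $X-2i\tau$. So the joint spectrum of $(X,\Omega)$ is $i\RR\times\spec\Omega$. If $\alpha^2$ belonged to $\spec\Omega$, the point $(0,\alpha^2)$ would give $0\in\spec T$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:V}
Suppose $s\geq 0$ and $(2s+1)^2\notin\spec\Omega$. If $h\in G$ centralizes $U$ and $V'=\Ad(h)V$, then
\begin{align*}
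\norm{f}_{V',s}\leq C\norm{Uf}_{V',s+1},\qquad f\in\HH^\infty.
\end{align*}
\end{corollary}
\begin{proof}
For $h=e$ this follows from \eqref{eq:hom}, together with \eqref{eq:gap} if $s>0$. In general, apply that case to $\pi(h)^{-1}f$.
\end{proof}

\section{Coboundary for the flow of an extremal element}\label{sec:main}
\subsection{A basis of conjugates of $V$}
\begin{lemma}\label{le:span}
If $U$ is extremal, there are $h_1,\dots,h_N\in G$ centralizing $U$ such that the vectors $V_i=\Ad(h_i)V$ form a basis of $\fg$.
\end{lemma}
\begin{proof}
The subalgebra $\mathfrak n=\fg_{>0}=\fg_1\oplus\RR U$ centralizes $U$. The span of $\Ad(\exp\mathfrak n)V$ is invariant under $\ad\mathfrak n$. It therefore contains $\UU(\mathfrak n)\cdot V$, where $\UU$ denotes the enveloping algebra, acting by the adjoint representation. Since $\fg_{\leq-2}=\RR V$, the subalgebra $\fg_{\leq0}$ preserves the line $\RR V$. By the Poincar\'e--Birkhoff--Witt theorem and the simplicity of $\fg$,
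\[
\UU(\mathfrak n)\cdot V=\UU(\mathfrak n)\,\UU(\fg_{\leq0})\cdot V=\UU(\fg)\cdot V=\fg.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:main}} By Lemma \ref{le:apriori} we must decide when \eqref{eq:apriori} holds.

\medskip
\noindent\textbf{\emph{Sufficiency.}} If $(2s+1)^2\notin\spec\Omega$, then Lemma \ref{le:basis}, Lemma \ref{le:span} and Corollary \ref{cor:V} give
\begin{align*}
\norm{f}_s\leq C\sum_i\norm{f}_{V_i,s}\leq C\sum_i\norm{Uf}_{V_i,s+1}\leq C\norm{Uf}_{s+1}.
\end{align*}
If $s$ is arbitrary and $\sigma>s+1$, we apply this with some $s'\in(s,\sigma-1)$ such that $2s'\notin\ZZ$.

\medskip
\noindent\textbf{\emph{Necessity.}} Suppose \eqref{eq:apriori} holds. Choose a basis of $\fg$ consisting of $V$ and of weight vectors of weight at least $-1$. Apply \eqref{eq:apriori} to $\pi(a_t)f$, where $t\geq0$ and $0\neq f\in\HH^\infty$. Lemma \ref{le:basis} and \eqref{eq:scale} yield
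\begin{align*}
e^{2st}\norm{\abs{V}^sf}\leq Ce^{-2t}\bigl(e^{2\sigma t}\norm{\abs{V}^\sigma Uf}+e^{\sigma t}\norm{Uf}_\sigma\bigr),
\end{align*}
with $C$ independent of $t$ and $f$. Since $\abs{V}^sf\neq0$, letting $t\to\infty$ shows that $\sigma\geq s+1$. If $\sigma=s+1$, we divide by $e^{2st}$ and obtain \eqref{eq:hom} in the limit. Then $(2s+1)^2\notin\spec\Omega$ by Proposition \ref{po:V}.\qed

\subsection{Proof of Corollary \ref{cor:sl}} The vector $U=\fu_{i,j}$ is extremal, and $\pi$ has a spectral gap by property $(T)$. We take $V=\fu_{j,i}$.

\medskip
\noindent\textbf{\emph{Proof of (1) and (2).}} By \cite[Theorem 2.1(1)]{W12}, a solution $f\in\HH$ of $Uf=g$ with $g\in\HH^\infty$ lies in $\HH^\infty$. This is our only use of that theorem. Both assertions now follow from Theorem \ref{th:main} and Lemma \ref{le:apriori}. If the best constants in (1) were unbounded along a sequence of representations, the estimate would fail in their direct sum, which has no nonzero invariant vectors.

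\medskip
\noindent\textbf{\emph{Proof of (3).}} We must show that $\nu^2\in\spec\Omega$ for every integer $\nu\geq1$. Since $n\geq3$, the group $S\cong SL(2,\RR)$ contains no nontrivial normal subgroup of $G$. So for $\gamma\in\Gamma\setminus\{e\}$ the algebraic set $\{h\in G:h\gamma h^{-1}\in S\}$ is proper, and has measure zero. Hence some $x\in G/\Gamma$ has trivial stabilizer in $S$.

Let $\epsilon>0$. All discrete series representations occur in $L^2(S)$. By Theorem \ref{th:poulsen} there is thus $\phi\in C_c^\infty(S)$ with $\norm{(\Omega-\nu^2)\phi}<\epsilon\norm{\phi}$. Let $O\subset S$ be a relatively compact open set containing its support, and let $B$ be a ball about $0$ in a linear complement of $\fs$ in $\fg$. If $B$ is small, the map $(h,z)\mapsto h\exp(z)x$ embeds $O\times B$ as an open subset of $G/\Gamma$. By $S$-invariance, the measure pulls back to a product $dh\,d\mu(z)$.

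Choose $0\neq\beta\in C_c^\infty(B)$ with $\int\beta\,d\mu=0$. Then $F=\phi(h)\beta(z)$ is a smooth compactly supported function of zero average, and $\norm{(\Omega-\nu^2)F}<\epsilon\norm{F}$. As $\epsilon$ is arbitrary, $\nu^2\in\spec\Omega$.\qed

\section{Proof of Theorem \ref{th:nontame}}\label{sec:nontame}
We construct a function $F$ supported near an orbit segment, such that $UF$ is supported near the two ends. Its phase is chosen so that, after rescaling, it oscillates much faster along the interior of the segment than at the ends.

\subsection{Construction of the phase} Let $Z\notin\ft$. Let $-r$ be the lowest weight occurring in $Z$, and let $Z_0$ be the component of that weight. Then $r\geq2$ and $Z_0\notin\fs$. Write $\fg$ as the direct sum of $\fs$ and further irreducible $\fs$-modules. One of the latter, say $E$, carries a nonzero component of $Z_0$.

Write the highest weight of $E$ as $l=2b+\varepsilon$, where $\varepsilon\in\{0,1\}$. Let $e_0$ be a lowest weight vector of $E$ and put $e_j=(\ad U)^je_0$, so that $e_j$ has weight $2j-l$. Note that $2j-l<-\varepsilon$ if and only if $j<b$. In particular, the component of $Z_0$ in $E$ is a nonzero multiple of some $e_{j_0}$ with $j_0<b$.

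Put $p(t)=t^b(1-t)^b$. Define $\xi\in\fg^*$ by $\xi(e_j)=p^{(j)}(0)$ and by $\xi=0$ on the other summands. Then $\xi(U)=0$. Since $\deg p\leq l$, Taylor's formula gives
\begin{align}\label{eq:taylor}
\xi(e^{t\ad U}e_j)=p^{(j)}(t).
\end{align}

The flow is ergodic, so it has a non-periodic point $x$. Put $x_t=\exp(-tU)x$. The map
\begin{align*}
(t,z)\mapsto\exp(-tU)\exp(-z)x,
\end{align*}
with $-1<t<2$ and $z$ in a small ball of a complement of $\RR U$ in $\fg$, is a chart in which $U=\partial_t$. Define $\psi(t,z)=\xi(z)$. Then $U\psi=0$, and $(Y\psi)(x)=\xi(Y)$ for all $Y\in\fg$. By the invariance of $\psi$ under the flow,
\begin{align*}
(Y\psi)(x_t)=\xi(e^{t\ad U}Y).
\end{align*}
Since $p$ vanishes to order $b$ at $0$ and at $1$, \eqref{eq:taylor} implies
\begin{align}\label{eq:ends}
(Y\psi)(x_0)=(Y\psi)(x_1)=0\qquad\text{for }Y\in\fg_j,\ j<-\varepsilon.
\end{align}
On the other hand, $(Z_0\psi)(x_t)$ is a nonzero multiple of $p^{(j_0)}(t)$. So it has no zero on some closed interval $I\subset(0,1)$ of positive length.

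\subsection{The test functions} Let $\lambda\to\infty$ and put
\begin{align*}
\delta=\lambda^{-(m-\varepsilon)},\qquad K=\lambda^{2m-\varepsilon}=\lambda^\varepsilon\delta^{-2}=\lambda^m\delta^{-1}.
\end{align*}
Let $\theta$ be a smooth function on $\RR$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\beta(z)$ be smooth, compactly supported, and equal to $1$ for $\abs{z}\leq1$. Define
\begin{align*}
F(t,z)=e^{i\psi/\delta^2}\,\beta(z/\delta)\,\bigl(\theta(t/\delta)-\theta((t-1)/\delta)\bigr),
\qquad f=\pi(a_{\log\lambda})\Bigl(F-\int F\Bigr),
\end{align*}
the invariant measure being normalized to have mass one. Then $f\in\HH^\infty$. Put $N=\dim G$. The constants below do not depend on $\lambda$.

\medskip
\noindent\textbf{Upper bound for $Uf$.} For $t_0\in\{0,1\}$, call a family of functions a \emph{packet at $t_0$} if it has the form
\begin{align*}
e^{i\psi/\delta^2}A_\lambda\bigl((t-t_0)/\delta,\,z/\delta\bigr),
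\end{align*}
where the $A_\lambda$ have support in a fixed compact set and are bounded in every $C^j$ norm. A packet has $L^2$ norm $O(\delta^{N/2})$, and $\delta\,UF$ is the difference of a packet at $0$ and a packet at $1$.

For every $Y\in\fg$ the operator $\delta^2Y$ maps packets at $t_0$ to packets at $t_0$. If $(Y\psi)(x_{t_0})=0$, the same is true of $\delta Y$. Indeed, $\delta^{-1}Y\psi$ is then bounded on compact sets in the rescaled variables, together with all its derivatives.

Now $K^{-1}\lambda^{-j}\leq\delta^2$ for $j\geq-\varepsilon$, and $K^{-1}\lambda^{-j}\leq\delta$ for $j\geq-m$. So by \eqref{eq:ends}, $K^{-1}\lambda^{-j}Y$ preserves packets for every $j$ and every $Y\in\fg_j$. By \eqref{eq:scale},
\begin{align}\label{eq:upper}
\norm{Uf}_\sigma\leq CK^\sigma\delta^{N/2-1}
\end{align}
for integers $\sigma\geq0$. By interpolation this holds for all real $\sigma\geq0$.

\medskip
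\noindent\textbf{Lower bound for $Z^kf$.} By \eqref{eq:scale}, $\norm{Z^kf}=\lambda^{rk}\norm{Z_\lambda^kF}$, where $Z_\lambda\to Z_0$ in $\fg$. The set $\{t\in I,\ \abs{z}<\delta\}$ has measure at least $c\,\delta^{N-1}$. For large $\lambda$ we have $F=e^{i\psi/\delta^2}$ and $\abs{Z_\lambda\psi}\geq c$ on this set, and there
\begin{align*}
\abs{Z_\lambda^kF}=\delta^{-2k}\abs{Z_\lambda\psi}^k+O(\delta^{-2k+2})\geq c\,\delta^{-2k}.
\end{align*}
Hence
\begin{align}\label{eq:lower}
\norm{Z^kf}\geq c\,(\lambda^r\delta^{-2})^k\delta^{(N-1)/2}=cK^{\gamma k}\delta^{(N-1)/2},
\qquad \gamma=1+\frac{r-\varepsilon}{2m-\varepsilon}.
\end{align}

\subsection{Conclusion} If $\norm{Z^kf}\leq C\norm{Uf}_\sigma$, then \eqref{eq:upper} and \eqref{eq:lower} give
\begin{align*}
K^{\gamma k}\leq CK^\sigma\delta^{-1/2}\leq CK^{\sigma+1/4}.
\end{align*}
Since $\gamma>1$ and $K\to\infty$, this proves (1).

If $U$ is not extremal, we may take $Z\in\fg_{-m}\setminus\RR V$. Then $r=l=m$. So $\gamma=\frac32$ for even $m$, and $\gamma=1+\frac{m-1}{2m-1}\geq\frac75$ for odd $m$. With Lemma \ref{le:apriori} this proves (2), and shows that the equation is not tame. If $U$ is extremal, it is tame by Theorem \ref{th:main}.\qed

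\section{Coboundary for a general unipotent flow}\label{sec:general}
\subsection{Derivatives of weight at least two} Let $\UU_k$ be the space of elements of degree at most $k$ in the real enveloping algebra $\UU(\fg)$. It is a finite-dimensional $\fs$-module under the adjoint action. Let $\UU_k^+$ be the sum of its weight spaces of weight at least $2$. We write $D\mapsto D^*$ for the anti-automorphism with $Y^*=-Y$ for $Y\in\fg$. It preserves degrees and weights.

\begin{lemma}\label{le:weight}
If $k\geq2$ and $D\in\UU_k^+$, then $\norm{Df}\leq C\norm{Uf}_k$ for all $f\in\HH^\infty$.
\end{lemma}
\begin{proof}
We first show that
\begin{align}\label{eq:factor}
\UU_{2k}^+\subset\operatorname{span}\bigl(\UU_k\,\UU_k^+\bigr).
\end{align}
By the Poincar\'e--Birkhoff--Witt theorem, $\UU_{2k}^+$ is spanned by products $Y_1\cdots Y_q$, $q\leq2k$, of weight vectors whose weights are nondecreasing and have sum at least $2$. We may assume $q>k$. If $Y_{q-k}$ has weight at most $0$, so do all earlier factors, and the last $k$ factors have total weight at least $2$. Otherwise each of the last $k$ factors has positive weight, and their total weight is at least $k\geq2$. This proves \eqref{eq:factor}.

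Put $g=Uf$ and $M=\max\norm{Df}$, where $D$ runs over a fixed basis of $\UU_k^+$ consisting of weight vectors. By \eqref{eq:factor},
\begin{align}\label{eq:pair}
\abs{\langle Qf,g\rangle}\leq C_QM\norm{g}_k,\qquad Q\in\UU_{2k}^+.
\end{align}
If a basis element $D$ has weight $w\geq2$, then $D^*D\in\UU_{2k}$ has weight $2w$. In a finite-dimensional $\fs$-module every vector of positive weight lies in the image of $U$. Hence $D^*D=[U,Q]$ for some $Q\in\UU_{2k}$ of weight $2w-2\geq2$. Both $Q$ and $Q^*$ lie in $\UU^+_{2k}$, so \eqref{eq:pair} gives
\begin{align*}
\norm{Df}^2=\langle[U,Q]f,f\rangle=-\langle Qf,g\rangle-\langle g,Q^*f\rangle\leq CM\norm{g}_k.
\end{align*}
Thus $M^2\leq CM\norm{g}_k$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th:general}} Let $f\in\HH^\infty$ and $g=Uf$. We first show that
\begin{align}\label{eq:pure}
\norm{f}+\norm{Z^kf}\leq C\norm{g}_{k+\kappa+2}
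\end{align}
for all $Z$ in a spanning set of the subspace considered in (1).

\medskip
\noindent\textbf{Estimates along $V$ and its conjugates.} Corollary \ref{cor:V} with $s=k+\frac14$ gives \eqref{eq:pure} for $Z=V$. In particular it bounds $\norm{f}$. If $\fg_3=0$, every $W\in\fg_1$ commutes with $U$, and the same corollary gives \eqref{eq:pure} for
\begin{align*}
Z=\Ad(\exp W)V\in V+[W,V]+\fg_{\geq0}.
\end{align*}
Since $[\fg_1,V]=\fg_{-1}$, these vectors together with $\fg_{\geq0}$ span $\ft$.

\medskip
\noindent\textbf{Estimates along $\fg_j$, $j\geq1$.} For $Z\in\fg_j$ we have $Z^{k+1}\in\UU_{k+1}^+$ and $\norm{Z^kf}\leq\norm{f}+\norm{Z^{k+1}f}$. So \eqref{eq:pure} follows from Lemma \ref{le:weight}.

\medskip
\noindent\textbf{Estimates along $\fg_0$.} Let $W\in\fg_2$ and put $W_j=(\ad U)^jW$. Then $W_{\kappa-1}\in\fg_{2\kappa}=0$. Since $UW_jf=W_jg+W_{j+1}f$, Corollary \ref{cor:V} gives
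\begin{align*}
\norm{W_jf}_{V,s}\leq C\norm{g}_{s+2}+C\norm{W_{j+1}f}_{V,s+1},\qquad 2s\notin\ZZ.
\end{align*}
We use this with $s=k+j+\frac54$ for $j=0,\dots,\kappa-2$ and obtain
\begin{align}\label{eq:Wf}
\norm{Wf}_{V,k+1}\leq C\norm{g}_{k+\kappa+2}.
\end{align}

Now let $Z\in\fg_0$. Lemma \ref{le:weight} gives $\norm{Z^{k+1}Wf}\leq C\norm{g}_{k+2}$. By this bound, \eqref{eq:Wf}, and Theorem \ref{th:sub} applied to the vector $Wf$,
\begin{align}\label{eq:words}
\norm{DWf}\leq C\norm{g}_{k+\kappa+2}
\end{align}
for every word $D$ of length at most $k+1$ in $V$ and $Z$. We have
\begin{align*}
UZ^kf=Z^kg+\sum_{i=1}^k\binom ki Z^{k-i}\bigl((-\ad Z)^iU\bigr)f,
\end{align*}
and each $(-\ad Z)^iU$ lies in $\fg_2$. Hence Corollary \ref{cor:V} with $s=\frac14$, followed by \eqref{eq:words}, yields
\begin{align*}
\norm{Z^kf}\leq C\norm{UZ^kf}_{V,2}\leq C\norm{g}_{k+\kappa+2}.
\end{align*}
This completes the proof of \eqref{eq:pure}. Theorem \ref{th:sub} now gives (1).

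\medskip
\noindent\textbf{\emph{Proof of (2).}} For $j\geq1$, the map $(\ad V)^{\lceil j/2\rceil}$ sends $\fg_0$ or $\fg_1$, according to the parity of $j$, onto $\fg_{-j}$. So in $\UU(\fg)$ every element of $\fg$ is a linear combination of words of length at most $\kappa$ in $\RR V\oplus\fg_{\geq0}$. Every element of $\UU_k$ is then a linear combination of such words of length at most $\kappa k$. By (1) and \eqref{eq:pure}, $\norm{f}_k\leq C\norm{g}_{\kappa k+\kappa+2}$. Lemma \ref{le:apriori} gives admissibility. The last assertion follows because the solution is unique.\qed

\section{Proof of Theorem \ref{th:ranktwo}}\label{sec:ranktwo}
The upper bound is Theorem \ref{th:general}(2), since $\kappa=d$. For the lower bound we first take $\HH=L^2(\RR^n)$, where $\fg$ acts by the divergence-free linear vector fields. Schwartz functions are smooth vectors, and we test \eqref{eq:apriori} on a family of them. Let $\theta$ be as in Section \ref{sec:nontame}, let $0\neq\chi\in C_c^\infty((1,2))$, and let $R\to\infty$. We write $\partial_j=\partial_{x_j}$.

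\begin{case} $d=3$.

In suitable linear coordinates $U=x_2\partial_1+x_3\partial_2$. The functions $x_3,\dots,x_n$ and $Q=x_2^2-2x_1x_3$ are invariant. Put
\begin{align*}
f=e^{iRQ}\chi(Q)\,\chi(-Rx_3)\,\theta(x_1)\prod_{j\geq4}\chi(x_j).
\end{align*}
On the support of $f$ we have $0\leq x_1\leq R$, $\abs{x_2}\leq\sqrt2$ and $\abs{x_3}\leq2/R$. The function $Uf$ is obtained by replacing $\theta(x_1)$ with $x_2\theta'(x_1)$. Its support lies in a fixed bounded set and has measure $O(R^{-1})$, and its derivatives of order $j$ are $O(R^j)$. Hence, using interpolation for non-integer orders,
\begin{align*}
\norm{Uf}_\sigma\leq CR^{\sigma-1/2}.
\end{align*}

The support of $f$ has bounded measure, and on it
\begin{align*}
(x_1\partial_3)^kf=(-2iRx_1^2)^kf+O(R^{3k-1}).
\end{align*}
After the measure preserving substitution $x_1=R\tilde x_1$, $x_3=\tilde x_3/R$, the function $\abs{f}$ converges pointwise to a function that is nonzero on an open set. By Fatou's lemma, $\norm{f}_k\geq cR^{3k}$. So \eqref{eq:apriori} with $s=k$ forces $\sigma\geq3k+\frac12$.
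\end{case}

\begin{case} $d=2$.

In suitable linear coordinates $U=x_2\partial_1-x_3\partial_4$. Take the Fourier transform in $(x_3,x_4)$, with dual variables $(y_3,y_4)$. Then $U$ becomes $x_2\partial_1+y_4\partial_{y_3}$, and each $x_i\partial_j$ becomes a constant multiple of a product $AB$ with
\begin{align*}
A\in\{x_1,x_2,\partial_{y_3},\partial_{y_4},x_5,\dots,x_n\},\qquad
B\in\{\partial_1,\partial_2,y_3,y_4,\partial_5,\dots,\partial_n\}.
\end{align*}
The functions $t_1=x_1/x_2$ and $t_2=y_3/y_4$ satisfy $Ut_1=Ut_2=1$. In the new variables define the smooth compactly supported function
\begin{align*}
f=\chi(x_2)\,\chi(y_4)\,\chi\Bigl(\frac{t_1-t_2}{R}\Bigr)\,\theta(t_1)\,\theta(-t_2)\prod_{j\geq5}\chi(x_j).
\end{align*}
For $R\geq2$ we have $Uf=g_1-g_2$, where $g_1$ and $g_2$ are obtained by replacing the product $\theta(t_1)\theta(-t_2)$ with $\theta'(t_1)$ and $\theta'(-t_2)$ respectively.

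After the substitution $y_3=R\tilde y_3$, the functions $g_1$ have support in a fixed compact set and are bounded in every $C^j$ norm, and each operator $R^{-1}AB$ preserves this property. The same holds for $g_2$ after the substitution $x_1=R\tilde x_1$. Hence
\begin{align*}
\norm{Uf}_\sigma\leq CR^{\sigma+1/2}.
\end{align*}
The vector field $x_1\partial_3$ has become multiplication by $ix_1y_3$. Making both substitutions and using Fatou's lemma, we get $\norm{f}_k\geq c\norm{(x_1y_3)^kf}\geq cR^{2k+1}$. So \eqref{eq:apriori} with $s=k$ forces $\sigma\geq2k+\frac12$.
\end{case}

It remains to pass to the space of unimodular lattices $\Lambda\subset\RR^n$. Note that $n\geq3$. For an even $F\in C_c^\infty(\RR^n)$, the formulas of Siegel and Rogers \cite{Rog} say that the function
\begin{align*}
\Lambda\mapsto\sum_{v\in\Lambda\text{ primitive}}F(v)-\frac1{\zeta(n)}\int_{\RR^n}F
\end{align*}
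has zero average and squared norm $2\zeta(n)^{-1}\norm{F}^2$. So the even part of $L^2(\RR^n)$ is a subrepresentation of $L^2_0(SL(n,\RR)/SL(n,\ZZ))$. In both cases above $f(x)$ and $f(-x)$ have disjoint supports. The even function $f(x)+f(-x)$ therefore satisfies the same bounds as $f$, which completes the proof.\qed

\end{document}
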